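\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\E}{\mathbb{E}}

\title{Fast Fourier Transforms for finite Gelfand pairs\\ and homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a finite group $G$ act transitively on a set $X$ with $N$ elements. A Fourier transform on $X$ is a change of basis from the delta functions to an orthonormal basis adapted to the decomposition of the function space into irreducible representations. Applying it directly takes about $N^2$ operations. Faster algorithms are known for groups acting on themselves and for particular spaces, such as the Johnson graph.

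We show that if every irreducible representation occurs at most $\mu$ times, then a Fourier transform on $X$ can be applied with $O(\mu^{2-\omega/2}N^{\omega/2+\epsilon})$ operations. Here $\omega$ is the exponent of matrix multiplication, and the implied constant depends only on $\epsilon$. Thus every finite Gelfand pair has a Fourier transform of exponent $\omega/2\le 9/8$, and every finite homogeneous space has one of exponent $1+\omega/4\le 25/16$. The proof combines chains of subgroups, Clifford theory, and a bound for the restriction of characters of a finite group of Lie type to a Borel subgroup.

As a consequence, the same bounds hold for computing an isotypic projection of a function, or all its isotypic weights, and for expanding a function in a suitable orthonormal eigenbasis of a vertex-transitive graph.
\end{abstract}

\noindent\textbf{AMS-classification numbers:}\quad 65T50, 43A85, 20C15, 20C33, 68W30

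\section{Introduction}

A finite homogeneous space is a finite set $X$ with a transitive action of a group $G$. The space $\mathcal F$ of complex functions on $X$ is a representation of $G$. When no irreducible representation occurs in it twice, $G$ and a point stabilizer are said to form a \emph{Gelfand pair}. The Johnson graph, the Hamming graph and all other distance-transitive graphs come from Gelfand pairs (see \cite{CST}).

Data with a symmetry, such as rankings, committees or matchings, are functions on a homogeneous space. Spectral analysis in the sense of Diaconis \cite{Diaconis} studies such data through their projections onto the isotypic components of $\mathcal F$. The basic computational task is to write a given function in a basis adapted to these components, that is, to apply a Fourier transform.

The case $X=G$ has a general theory, which starts from the algorithm of Cooley and Tukey for cyclic groups \cite{CT}. Let $\omega$ be the exponent of matrix multiplication. The work of Beth and Clausen \cite{Beth,Clausen} gives $O(|G|^{1+\omega/4+\epsilon})$ operations for every finite group, and Umans \cite{Umans} lowered the exponent to $\omega/2$. These results say little about a space with $N$ points, because $|G|$ can be exponential in $N$.

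Other homogeneous spaces have been treated one family at a time. Iglesias and Natale \cite{IN} compute the transform on the Johnson graph $J(n,k)$ with $O(n\binom nk)$ operations. Maslen, Rockmore and Wolff \cite{MRW} treat quotients along the standard subgroup chains of certain groups, and P\"uschel \cite{Pu} factors the decomposition matrices of monomial representations of solvable groups. Hansen, Koyama, McDermott, Orrison and Wolff \cite{HKMOW} bound the cost in terms of the multiplicities along a given subgroup chain, and evaluate the bound for some spaces of tabloids. For distance-transitive graphs there are fast transforms of radial functions \cite{DHR}, and isotypic projections can be computed by Lanczos iteration \cite{MOR}. We know of no earlier bound $O(N^{2-\eta})$, with $\eta>0$, that holds for all homogeneous spaces, or for all Gelfand pairs.

In this paper we prove such a bound. If $\mu$ is the largest multiplicity of an irreducible representation in $\mathcal F$, we show that a unitary Fourier transform on $X$, and its inverse, can be applied with
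$$
O\big(\mu^{2-\omega/2}\,N^{\omega/2+\epsilon}\big)
$$
operations, with a constant that depends only on $\epsilon$. For Gelfand pairs $\mu=1$, so Umans' exponent $\omega/2$ holds for \emph{every} multiplicity-free space. In general $\mu\le\sqrt N$, so the Beth--Clausen exponent $1+\omega/4$ holds for \emph{every} homogeneous space. The bound $\omega\le 9/4$ (\cite{OpenAI}, see also \cite{DLSW}) turns these exponents into $9/8$ and $25/16$. When $G$ is solvable, symmetric, or of Lie type over a fixed field, we obtain the exponent $\omega/2$ for all its homogeneous spaces, whatever the multiplicities.

We count additions and multiplications by precomputed complex constants. Copying, reordering and discarding coordinates are free. As in \cite{Umans}, we do not charge for constructing the bases and the constants. Unlike in \cite{Umans}, the bases of the irreducible representations are chosen by the algorithm, and this cannot be avoided. For the symmetric group on $N$ points one component has dimension $N-1$, and a count of parameters shows that a generic orthonormal basis of it needs $\Omega(N^2)$ operations. For special families, including the Johnson graph, the known quasi-linear bounds remain better than our general one.

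Passing through intermediate bases supported on the orbits of a subgroup chain is the method of \cite{IN,HKMOW}. Our treatment of normal subgroups of prime index adapts that of Beth and of Clausen and Baum \cite{Beth,CB}. Clifford theory and Borel subgroups were used for the group case in \cite{Umans,HU}. Two further things are needed here. One is a choice of subgroups whose cost depends on $N$ and not on $|G|$. The other is a way to turn small multiplicities into savings for groups of Lie type over large fields. This is Theorem \ref{Borel}, a finite analogue of the principle that multiplicity-free spaces are spherical; the opposite implication is studied in \cite{AA,Sh}. The proof uses the classification of finite simple groups.

In Section \ref{Fourier bases} we define Fourier bases and bound the cost of passing from one to another.
In Section \ref{Chains} we divide the simple groups into good and bad ones and construct subgroup chains in the good ones.
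In Section \ref{Intermediate} we use these chains to compute the transform when all composition factors are good (Theorem \ref{Good groups}).
In Section \ref{Borel section} we prove the character bound that handles the bad groups (Theorem \ref{Borel}).
In Section \ref{Adapted} we split the general problem along normal subgroups.
In Section \ref{Computation} we prove the main result (Theorem \ref{Main}).
In Section \ref{Applications} we apply it to isotypic components and to graphs.

\section{Fourier bases}\label{Fourier bases}

All groups are finite, unless printed in bold, and all modules are complex and finite-dimensional. Fix $\epsilon>0$ small enough that $\nu=\omega/2+\epsilon\le 3/2$. Outside Section \ref{Borel section}, implied constants depend only on $\epsilon$.

\begin{definition}
A \emph{system of models} for a group $K$ is a choice of one unitary matrix representation in each class of irreducible representations. A basis of a $K$-module $M$ is a \emph{Fourier basis} if it is a union of blocks, each spanning a submodule on which $K$ acts by one of the models. A \emph{Fourier transform} on a homogeneous space is the change of basis from the delta functions to an orthonormal Fourier basis of $\mathcal F$, for some system of models.
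\end{definition}

We write $d_\sigma$ for the degree of a model $\sigma$ and $m_\sigma$ for its multiplicity in $M$. A Fourier basis is the same thing as a basis of each space $\Hom_K(\sigma,M)$: its elements are the images of the standard basis vectors.

Given models for a subgroup $K'\le K$, we can choose models for $K$ whose restrictions are block-diagonal, with models of $K'$ as blocks. We call them \emph{adapted}. Every Fourier basis for $K$ is then a Fourier basis for $K'$.

Cutting into square blocks shows that a fixed $m\times m$ matrix can be applied to $h$ vectors with
\begin{equation}\label{MM}
O\big((mh)^\nu\big)\ \text{ operations if } m\le h,\qquad O\big(m^2h^{2\nu-2}\big)\ \text{ operations if } m>h .
\end{equation}
We will often use that $\sum x_i^\nu\le(\sum x_i)^\nu$ for $x_i\ge0$.

\begin{lemma}\label{Change}
Let $c,t\ge 1$ and suppose that $\dim\End_K(M)\le tc\dim M$. Then the change between two Fourier bases of $M$, for the same models, can be applied to $c$ vectors with $O(t^{2-\nu}(c\dim M)^\nu)$ operations.
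\end{lemma}
\begin{proof}
For each $\sigma$, the change of basis applies one $m_\sigma\times m_\sigma$ matrix to $cd_\sigma$ vectors. By (\ref{MM}), the terms with $m_\sigma\le cd_\sigma$ cost $O((c\dim M)^\nu)$ in total. The others cost a constant times
$$
\sum_\sigma (m_\sigma^2)^{2-\nu}(cm_\sigma d_\sigma)^{2\nu-2}\le\Big(\sum_\sigma m_\sigma^2\Big)^{2-\nu}(c\dim M)^{2\nu-2},
$$
by H\"older's inequality, since the two exponents add up to $\nu\ge1$. Finally, $\sum m_\sigma^2=\dim\End_K(M)$.
\end{proof}

In particular the lemma applies with $t=\mu$ when all multiplicities are at most $\mu$.

\begin{definition}
A \emph{$K$-bundle} over a $K$-set $Y$ is a $K$-module $V=\bigoplus_{y\in Y}V_y$ with $gV_y=V_{gy}$, together with a basis of each fiber $V_y$. Its \emph{rank} is $\max_y\dim V_y$. For $\Omega\subseteq Y$ we put $V_\Omega=\bigoplus_{y\in\Omega}V_y$.
\end{definition}

Points with zero fiber are always discarded. The space $\mathcal F$ is a bundle of rank one over $X$.

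\begin{lemma}\label{Orbits}
If $V$ has rank at most $c$ and $K$ has $t$ orbits on $Y$, then $m_\sigma\le tcd_\sigma$ for all $\sigma$. Hence Lemma \ref{Change} applies to $V$ with these values of $c$ and $t$.
\end{lemma}
\begin{proof}
By Frobenius reciprocity, the orbit of $y$ contributes $\dim\Hom_{K_y}(\sigma,V_y)\le cd_\sigma$ to $m_\sigma$. So $\sum m_\sigma^2\le tc\sum m_\sigma d_\sigma=tc\dim V$.
\end{proof}

\section{Chains of subgroups in simple groups}\label{Chains}

With finitely many exceptions, a nonabelian simple group is alternating or has the form $S=\mathbf G^F/Z(\mathbf G^F)$, where $\mathbf G$ is a simple, simply connected algebraic group and $F$ is a Steinberg endomorphism. Let $r$ be the rank of $\mathbf G$. Let $q$ be the absolute value of the eigenvalues of $F$ on the character group of an $F$-stable maximal torus; it is irrational for the Suzuki and Ree groups. We use the following facts (see \cite[Chapter 5]{KL}).
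\begin{enumerate}
\item[(S1)] There is an absolute constant $a>0$ such that every nontrivial projective representation of $S$ has degree at least $q^{ar}$ \cite{LS}. So every proper subgroup of $S$ has index at least $q^{ar}$.
\item[(S2)] We have $|S|\le q^{O(r^2)}$, and $\mathrm{Out}(S)$ is solvable of order $O(r\log q)$.
\item[(S3)] With finitely many exceptions, every perfect central extension of $S$ is a quotient of $\mathbf G^F$.
\end{enumerate}

From now on $N$ is an integer that is large in terms of $\epsilon$, and $b=N^\epsilon$. The number $\delta>0$ depends only on $\epsilon$ and is chosen in Lemma \ref{Thin}.

\begin{definition}
A simple group is \emph{bad} if it is of Lie type with $q>N^\delta$, and \emph{good} otherwise. A group is good if all its composition factors are good. A step $K>K'$ in a chain of subgroups is \emph{cyclic} if $K'$ is normal of prime index. It is \emph{thin} if $K'$ has at most $b$ orbits on every transitive $K$-set with at most $N$ points.
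\end{definition}

A step of index at most $b$ is thin. The preimage of a thin step under a surjective homomorphism is thin.

\begin{lemma}\label{Thin}
If $\delta$ is small enough, every good nonabelian simple group $S$ has a chain from $S$ to $1$ in which each step is cyclic or thin, and at most $b$ steps are not cyclic.
\end{lemma}
\begin{proof}
The single step $S>1$ is thin if $|S|\le b$, or if $S$ has no proper subgroup of index at most $N$. The first case covers any fixed finite set of groups. By (S2) it also covers the good groups of Lie type with $r\le12$, once $\delta$ is small. So we may assume that $S$ is alternating or classical with $r>12$, and has a proper subgroup of index at most $N$. Put $s=\lceil 2/\epsilon\rceil$. Below, $H$ denotes any subgroup of index at most $N$ in $S$.

Let $S=A_n$, so that $n\le N$. If $n\le b$, we take the chain of point stabilizers. If $n>b$, then $[S:H]<n^{1/\epsilon}<\binom ns$. Hence $H$ contains the pointwise stabilizer of fewer than $s$ points \cite[Theorem 5.2A]{DixM}. A Sylow $2$-subgroup of $\Sym(n)$ is the automorphism group of a forest of complete binary trees of distinct heights. The orbit of an $s$-tuple of leaves is determined by the trees containing them and by their mutual distances. So a Sylow $2$-subgroup $Q$ of $S$ has $(\log N)^{O(1)}\le b$ orbits on $s$-tuples, and therefore on $S/H$. Thus $S>Q$ is thin, and we continue with cyclic steps.

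Let $S$ be classical, and let $Q$ be the stabilizer of a singular point of the natural module (any point, in the linear case). By Witt's lemma, the orbit of an $s$-tuple of vectors under the isometry group is determined by their linear relations and by the values of the form on them. The derived group has index at most $\max(q+1,4)$ in the isometry group. So $S$ has at most $q^{O(s^2)}$ orbits on $(S/Q)^s$. If $H$ has $t$ orbits on $S/Q$, then it has at least $t^s$ orbits on $(S/Q)^s$, and therefore
$$
t^s\le Nq^{O(s^2)} .
$$
As $q\le N^\delta$, this gives $t\le b$ for small $\delta$. Since $t$ is also the number of $Q$-orbits on $S/H$, the step $S>Q$ is thin. The only nonabelian composition factor of $Q$ is a classical group of smaller rank with the same $q$. By induction, a composition series of $Q$ can be refined into cyclic and thin steps. Finally $q^{ar}\le N$ by (S1), so the whole chain has at most $\log_2|S|=O(\log^2N)\le b$ steps.
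\end{proof}

\section{The intermediate bases}\label{Intermediate}

We now attach a Fourier basis to each orbit of each group in a chain. Work is done only at the steps where an orbit splits. This makes the cost independent of the length of the chain.

\subsection{Cyclic steps}

\begin{lemma}\label{Cyclic}
Let $K'$ be normal of prime index $p$ in $K$, with adapted models. Let $V$ be a $K$-bundle of rank at most $c$ over a transitive $K$-set, on which $K'$ has $p$ orbits $\Omega_0,\dots,\Omega_{p-1}$. Given the coordinates of $c$ vectors in Fourier bases of the $K'$-modules $V_{\Omega_i}$, we can compute their coordinates in a Fourier basis of $V$ with $O(z^\nu+z\log p)$ operations, where $z=c\dim V$.
\end{lemma}
\begin{proof}
Choose $g\in K\setminus K'$ and number the orbits so that $g\Omega_i=\Omega_{i+1}$, with indices modulo $p$. Let $\sigma$ be a model of $K'$.

Suppose $\sigma$ is not $K$-invariant. Then it induces an irreducible representation $\rho$. The restriction of $\rho$ is the sum of the inequivalent summands $\rho(g)^h\sigma$, for $0\le h<p$, and each is spanned by standard basis vectors of the model. A $K'$-map $\sigma\to V_{\Omega_i}$ extends uniquely to a $K$-map $\rho\to V$, which sends $\rho(g)^h\sigma$ into $V_{\Omega_{i+h}}$. So the $\rho$-isotypic component has a Fourier basis for $K$ in which each block for $K'$ lies in a single $V_{\Omega_i}$.

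Suppose $\sigma$ is invariant. The models of $K$ lying over it are $\rho\otimes\lambda$, where $\rho$ extends $\sigma$ and $\lambda$ runs over the characters of $K/K'$. The operator $\gamma(\varphi)=g\varphi\rho(g)^{-1}$ on $\Hom_{K'}(\sigma,V)$ satisfies $\gamma^p=1$, and it carries $\Hom_{K'}(\sigma,V_{\Omega_i})$ onto $\Hom_{K'}(\sigma,V_{\Omega_{i+1}})$. Choose a basis $\varphi_1,\dots,\varphi_m$ of $\Hom_{K'}(\sigma,V_{\Omega_0})$, and use the $\gamma^i\varphi_l$ as a basis for $\Omega_i$. Then the maps $\sum_i\lambda(g)^{-i}\gamma^i\varphi_l$ form a basis of $\Hom_K(\rho\otimes\lambda,V)$.

We have described a Fourier basis of each $V_{\Omega_i}$. By Lemma \ref{Orbits} with $t=1$, passing to these bases costs $O(z^\nu)$. What remains is a set of ordinary discrete Fourier transforms of length $p$ on disjoint groups of coordinates, each costing $O(p\log p)$ \cite{CB}.
\end{proof}

\subsection{Good groups}

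\begin{thm}\label{Good groups}
Every good group $K$ has a system of models with the following property. Let $V$ be a $K$-bundle of rank at most $c$ over a set with at most $N$ points. Then the coordinates of $c$ vectors in Fourier bases of the modules $V_\Omega$, one for each orbit $\Omega$, can be computed with $O(b^3(c\dim V)^\nu)$ operations.
\end{thm}
\begin{proof}
Refine a composition series of $K$ by Lemma \ref{Thin} into a chain $K=K_0>K_1>\dots>K_l=1$, and choose models adapted along the chain. For a $K_i$-orbit $\Omega$, we compute coordinates in a Fourier basis of the $K_i$-module $V_\Omega$ recursively. Put $z=c\dim V_\Omega$.

If $\Omega$ is a point, the given basis is a Fourier basis for $K_l$, and we apply Lemma \ref{Orbits} to $K_l$. Otherwise let $h\ge i$ be the largest index such that $K_h$ is transitive on $\Omega$, and first treat the $K_{h+1}$-orbits in $\Omega$. There are two cases.
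\begin{itemize}
\item The step $K_h>K_{h+1}$ is cyclic. Lemma \ref{Cyclic} gives a Fourier basis for $K_h$. A Fourier basis for $K_i$ is also one for $K_h$, so we reach it by Lemma \ref{Orbits} with $t=1$.
\item The step is thin. We reach a Fourier basis for $K_i$ by applying Lemma \ref{Orbits} to $K_{h+1}$, with $t\le b$.
\end{itemize}
In all cases the work on $\Omega$ itself is $O(bz^\nu)$.

It remains to bound the depth of the recursion, that is, the number of times the orbit of a given point shrinks along the chain. The orbits of a normal subgroup inside one orbit all have the same size. So the orbit shrinks at no more than $\log_2N$ cyclic steps, and within no more than $\log_2N$ composition factors. Each factor has at most $b$ steps that are not cyclic. The depth is therefore $O(b\log N)$. The orbits at a given depth are disjoint, so the total cost is $O(b^2\log N\,(c\dim V)^\nu)$.
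\end{proof}

For the Johnson graph and the chain of symmetric groups, each orbit splits into at most two orbits, and the intermediate bases above are those of \cite{IN}.

\section{Restriction to a Borel subgroup}\label{Borel section}

For a bad group we will go in a single step from a Borel subgroup to the whole group. The next theorem supplies the hypothesis of Lemma \ref{Change} for that step.

In this section $\mathbf G$ is a simple, simply connected algebraic group with root system $\Phi$ and Weyl group $W$, and $F$ is a Steinberg endomorphism with $q>2$. We fix an $F$-stable Borel subgroup $\mathbf B$ and an $F$-stable maximal torus $\mathbf T\subset\mathbf B$, and write $B=\mathbf B^F=TU$. Implied constants depend only on the rank $r$, and $\E$ denotes an average.

\begin{thm}\label{Borel}
For every $\chi\in\Irr(\mathbf G^F)$,
$$
\sum_{\chi'\in\Irr(\mathbf G^F)}\langle\chi,\chi'\rangle_B=O(\chi(1)).
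$$
\end{thm}

Let $\Theta$ be the sum of all irreducible characters of $\mathbf G^F$, so that the left side is $\langle\chi,\Theta\rangle_B$.

\subsection{Lusztig restriction}

Let $\mathbf L\supseteq\mathbf T$ be an $F$-stable Levi subgroup and $L=\mathbf L^F$. Let $R$ and ${}^*R$ be Lusztig induction and restriction between $L$ and $\mathbf G^F$. They are adjoint and preserve virtual characters. We need four consequences of the standard theory \cite{DigM,GM}.

\begin{enumerate}
\item[(L1)] \emph{If $x\in L$ has semisimple part $s$ and $C_{\mathbf G}(s)\subseteq\mathbf L$, then $f(x)={}^*Rf(x)$ for every class function $f$.}

This is the Curtis type formula \cite[Section 3.3]{GM}.

\item[(L2)] \emph{There is $C=O(1)$ such that ${}^*R\chi$ has at most $C$ irreducible constituents for every irreducible $\chi$, and all coefficients of ${}^*R\Theta$ have absolute value at most $C$.}

The Mackey formula writes $\|Rf\|^2$ as a sum of at most $|W|$ inner products of Lusztig restrictions from conjugates of $\mathbf L$ to their Levi subgroups. By induction on the dimension, $R$ and ${}^*R$ have bounded operator norm. Since coefficients are integers, (L2) follows.

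For a Frobenius map with $q>2$, the Mackey formula is the theorem of Bonnaf\'e and Michel \cite{BM}. For the Suzuki and Ree groups the Harish-Chandra case of the formula is enough. Indeed, $F$ has the irrational eigenvalues $\pm q$ on the real cocharacter space of $Z(\mathbf L)^\circ$, and the two eigenspaces are Galois conjugate. So a generic eigenvector for $q$ defines an $F$-stable parabolic subgroup with Levi subgroup $\mathbf L$.

\item[(L3)] \emph{If $Z\le Z(\mathbf L)^F$ and $\eta\in\Irr(Z)$, then $O(|T|/|Z|)$ irreducible characters of $L$ lie over $\eta$.}

Each of them occurs in a Deligne--Lusztig character $R_{\mathbf T'}^{\mathbf L}(\theta)$ with $\theta|_Z=\eta$, which has at most $|W|$ constituents. There are at most $|W|$ classes of tori $\mathbf T'$, and $|\mathbf T'^F|\le(q+1)^r=O(|T|)$.

\item[(L4)] \emph{If $\phi$ is a function on $T$, inflated to $B\cap L$, then $\|\mathrm{Ind}_{B\cap L}^L\phi\|^2\le|W|\,\|\phi\|_T^2$.}

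This follows from the Mackey formula for Harish-Chandra induction.
\end{enumerate}

We also use an elementary fact. Let $s\in T$ normalize $U'\le U$. By the Jordan decomposition, the map $(x,u)\mapsto xsux^{-1}$ from $U'\times C_{U'}(s)$ to $sU'$ is onto, with fibers of equal size. So every class function $f$ on $\langle s\rangle U'$ satisfies
\begin{equation}\label{Coprime}
\E_{u\in U'}\,f(su)=\E_{u\in C_{U'}(s)}\,f(su).
\end{equation}

\subsection{Proof of Theorem \ref{Borel}}

By (\ref{Coprime}),
\begin{equation}\label{Sum}
\langle\chi,\Theta\rangle_B=\frac1{|T|}\sum_{t\in T}\E_{u\in C_U(t)}\,\chi(tu)\overline{\Theta(tu)} .
\end{equation}
Since $\mathbf G$ is simply connected, $C_{\mathbf G}(t)$ is connected, and it is determined by the roots that are trivial on $t$. So only $O(1)$ centralizers occur. Fix one of them, $\mathbf C$, and let $\Sigma\subseteq Z(\mathbf C)^F$ be the set of $t\in T$ with this centralizer. Put $\mathbf L=C_{\mathbf G}(Z(\mathbf C)^\circ)$. It is an $F$-stable Levi subgroup containing $\mathbf C$.

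Start with $Z=(Z(\mathbf C)^\circ)^F$. As long as some root takes more than one but fewer than $2C|\Phi|$ values on $Z$, replace $Z$ by the kernel of that root. This happens at most $|\Phi|$ times. We end with a group $Z\le Z(\mathbf L)^F$ of bounded index in $Z(\mathbf C)^F$, on which each root is trivial or takes at least $2C|\Phi|$ values. Thus $\Sigma$ is covered by $O(1)$ cosets $sZ$ with $s\in\Sigma$. It suffices to show that $\Sigma\cap sZ$ contributes $O(\chi(1))$ to (\ref{Sum}).

Let $Z^*=\{z\in Z: sz\in\Sigma\}$. Its complement is the union of the sets $\{z:\alpha(sz)=1\}$ over the roots with $\alpha(s)\ne1$. Each of these is empty or is a coset of index at least $2C|\Phi|$. So $Z\setminus Z^*$ has density at most $1/(2C)$. Moreover $1_{Z^*}$ is a product of at most $|\Phi|$ functions of the form $1-1_{\text{coset}}$, so
\begin{equation}\label{Wiener}
1_{Z^*}=\sum_{\xi\in\Irr(Z)}a_\xi\,\xi\qquad\text{with}\qquad\sum_\xi|a_\xi|\le2^{|\Phi|}.
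\end{equation}

Write ${}^*R\chi=\sum_\zeta\psi_\zeta$ and ${}^*R\Theta=\sum_\eta\Psi_\eta$, grouping the constituents by their central characters on $Z$. At most $C$ of the $\psi_\zeta$ are nonzero, by (L2). For $z\in Z^*$ and $u\in C_U(s)$, (L1) gives
$$
\chi(szu)=\sum_\zeta\zeta(z)\psi_\zeta(su),\qquad\Theta(szu)=\sum_\eta\eta(z)\Psi_\eta(su).
$$
Hence the contribution of $\Sigma\cap sZ$ is
\begin{equation}\label{Contribution}
\frac{|Z|}{|T|}\sum_{\xi,\zeta}a_\xi\,\E_{u\in C_U(s)}\,\psi_\zeta(su)\overline{\Psi_{\xi\zeta}(su)} .
\end{equation}

We bound the two factors separately. Fix $u$ and put $Q=\sum_\zeta|\psi_\zeta(su)|^2$. By Parseval's identity, $Q$ is the mean over $z\in Z$ of $|\sum_\zeta\zeta(z)\psi_\zeta(su)|^2$. This quantity is at most $\chi(1)^2$ on $Z^*$, and at most $CQ$ everywhere. So $Q\le\chi(1)^2+Q/2$, and
\begin{equation}\label{First factor}
|\psi_\zeta(su)|\le\sqrt2\,\chi(1).
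\end{equation}

Next, let $\phi$ be the indicator function of $sZ\subseteq T$, inflated to $B\cap L$. The class function $|\Psi_\eta|$ is invariant under multiplication by $Z$, and $C_U(s)\subseteq U\cap L$. By (\ref{Coprime}) and Frobenius reciprocity,
$$
\frac{|Z|}{|T|}\,\E_{u\in C_U(s)}|\Psi_\eta(su)|=\big\langle|\Psi_\eta|,\mathrm{Ind}_{B\cap L}^L\phi\big\rangle_L\le\|\Psi_\eta\|\cdot\|\mathrm{Ind}_{B\cap L}^L\phi\| .
$$
We have $\|\Psi_\eta\|^2=O(|T|/|Z|)$ by (L2) and (L3), and $\|\mathrm{Ind}\,\phi\|^2=O(|Z|/|T|)$ by (L4). So the right side is $O(1)$. Together with (\ref{Wiener}) and (\ref{First factor}), this shows that (\ref{Contribution}) is $O(\chi(1))$. \qed

\section{Adapted decompositions}\label{Adapted}

For a general group, the subgroups that we use depend on the part of the module under consideration. To organize this we enlarge the problem. Fix $\mu\ge1$.

\begin{definition}
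A \emph{problem} $(\Gamma,Z,V,M,c)$ consists of
\begin{itemize}
\item a group $\Gamma$ and a central subgroup $Z$ such that $\Gamma/Z$ is a section of $\Sym(N)$;
\item a $\Gamma$-bundle $V$ of rank at most $c$ and dimension at most $N$, on which $Z$ acts by scalars;
\item a nonzero submodule $M\subseteq V$ in which all multiplicities are at most $\mu$.
\end{itemize}
Its \emph{size} is $z=c\dim V$. To \emph{solve} it is to compute, from the coordinates in $V$ of $c$ vectors of $M$, their coordinates in a Fourier basis of $M$ for some system of models.
\end{definition}

Put $\Lambda(z)=\mu^{2-\nu}b^3z^\nu$. Let $\kappa(\Gamma)$ be the number of nonabelian composition factors of $\Gamma$. The order of a nonabelian simple group is divisible by $4$, and $2^n$ does not divide $n!$ for $n\ge1$. So a section of $\Sym(n)$ has $\kappa\le n/2$.

\begin{lemma}\label{Gluing}
Let $A$ be normal in $\Gamma$, and partition $\Irr(A)$ into classes that are permuted by $\Gamma$. For a class $i$, let $\Gamma_i$ be its stabilizer and $M[i]$ the sum of the corresponding isotypic components of $M$. Then:

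a) the multiplicities of the $\Gamma_i$-module $M[i]$ are at most $\mu$;

b) if $\Gamma_i\ne\Gamma$, then $\dim M[i]\le\frac12\dim M$;

c) given the coordinates of $c$ vectors in Fourier bases of all the $M[i]$, for any models of the $\Gamma_i$, we can solve the problem with $O(\Lambda(z))$ further operations.
\end{lemma}
\begin{proof}
The class $i$ is stable under $\Gamma_i$ and $\Gamma_i$ contains the inertia group of each of its members. By the Clifford correspondence \cite[Theorem 6.11]{Isaacs}, if $\pi\in\Irr(\Gamma)$ and $\pi[i]\ne0$, then $\pi[i]$ is an irreducible $\Gamma_i$-module that determines $\pi$. This gives a). Conjugate classes give subspaces of equal dimension, which gives b).

For c), choose in each $\pi[i]$ an orthonormal basis that realizes its model. The union over $i$ is an orthonormal basis of $\pi$, which we use to define the model of $\pi$. A Fourier basis of $M$ is then a union of Fourier bases of the $M[i]$. We pass to these by Lemma \ref{Change} with $t=\mu$.
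\end{proof}

\subsection{Decomposition along the good radical}

Let $A$ be the largest good normal subgroup of $\Gamma$, which we call its \emph{good radical}. It contains $Z$, and $\Gamma/A$ has trivial good radical.

\begin{prop}\label{First}
If $A\ne Z$, the problem reduces with $O(\Lambda(z))$ operations to problems $(\Gamma',Z',V',M',c')$ whose sizes add up to at most $z$. For each of them $\dim M'\le\dim M$, and either $\dim M'\le\frac12\dim M$ or $\Gamma'/Z'\cong\Gamma/A$.
\end{prop}
\begin{proof}
Apply Theorem \ref{Good groups} to $A$ and $V$. For each model $\tau$ of $A$, this gives the coordinates of $c'=cd_\tau$ vectors of $M'=\Hom_A(\tau,M)$ in the space
$$
V'=\Hom_A(\tau,V)=\bigoplus_\Omega\Hom_A(\tau,V_\Omega),
$$
where $\Omega$ runs over the $A$-orbits. By Lemma \ref{Orbits}, each summand has dimension at most $c'$.

Let $I$ be the inertia group of $\tau$. Extend $\tau$ to a unitary projective representation $\tilde\tau$ of $I$, whose factor set is inflated from $I/A$ and takes values in roots of unity \cite[Chapter 11]{Isaacs}. The formula $\varphi\mapsto g\varphi\tilde\tau(g)^{-1}$ defines a projective action of $I/A$ on $V'$ that permutes the summands. So $V'$ is a bundle for a finite central extension $\Gamma'$ of $I/A$, whose kernel $Z'$ acts by scalars.

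The $\tau$-isotypic component of $M$ is the $I$-module $\tilde\tau\otimes M'$. Tensoring with $\tilde\tau$ preserves multiplicities and turns models of $\Gamma'$ into models of $I$. Thus $(\Gamma',Z',V',M',c')$ is a problem whenever $M'\neq0$, by Lemma \ref{Gluing} a) for the partition of $\Irr(A)$ into singletons. Its solution gives Fourier coordinates for $I$ on this component. The sizes add up to at most $\sum_\tau cd_\tau\dim\Hom_A(\tau,V)=z$. Parts b) and c) of Lemma \ref{Gluing} complete the proof.
\end{proof}

\subsection{Decomposition by supports}

Suppose now that $A=Z$. The socle of $\Gamma/Z$ is then a product $\bar S_1\times\dots\times\bar S_k$ of bad simple groups, and its centralizer is trivial. Let $S_i$ be the derived group of the preimage of $\bar S_i$ in $\Gamma$. The $S_i$ are perfect central extensions of the $\bar S_i$. They commute with each other and are permuted by $\Gamma$. Put $E=S_1\cdots S_k$. The group $\Gamma/EZ$ has a normal subgroup that embeds in $\prod\mathrm{Out}(\bar S_i)$, with quotient inside $\Sym(k)$.

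Put $P=N^{a\delta}$ and $j=\lceil1/(a\delta)\rceil$. By (S1), every nontrivial irreducible representation of $S_i$ has degree at least $P$, and every nontrivial orbit of $S_i$ has at least $P$ points. The \emph{support} of an irreducible $E$-module is the set of $i$ such that $S_i$ acts nontrivially on it. If the module has dimension at most $N$, its support has at most $j$ elements.

\begin{prop}\label{Second}
If $A=Z$ and $k\ge3j$, the problem reduces with $O(\Lambda(z))$ operations to problems whose sizes add up to at most $(1+4^j/P)z$. For each of them $\dim M'\le\dim M$ and $\kappa(\Gamma')\le\frac56\kappa(\Gamma)$.
\end{prop}
\begin{proof}
We apply Lemma \ref{Gluing} to the partition of $\Irr(E)$ by supports. For a support $J$ with $M[J]\ne0$, let $\Gamma_J$ be its stabilizer and put $E^J=\prod_{i\notin J}S_i$. The new problem will have group $\Gamma'=\Gamma_J/E^J$, with $Z'$ the image of $Z$, submodule $M'=M[J]$, and $c'=c$. Since the outer automorphism groups are solvable,
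$$
\kappa(\Gamma')\le j+k/2\le\tfrac56k\le\tfrac56\kappa(\Gamma).
$$
It remains to construct a small bundle containing $M[J]$.

Let $\Omega$ be an $E$-orbit in the base of $V$, and let $D=D(\Omega)$ be the set of $i$ such that $S_i$ acts nontrivially on $\Omega$. For $i\in D$, all orbits of $S_i$ on $\Omega$ have at least $P$ points. So the $S_i$-invariants make up at most a fraction $1/P$ of the dimension of any $E$-bundle over $\Omega$. Apply this to the space of functions on $\Omega$, whose constituents have supports of size at most $j$. We get $|D|(1-1/P)\le j$, so $|D|\le2j$.

The group $\prod_{i\notin D}S_i$ preserves each fiber over $\Omega$. Splitting the fibers by supports for this group, we write $V_\Omega=\bigoplus_{J_1}V_{\Omega,J_1}$ as a sum of $E$-bundles, where $J_1$ is disjoint from $D$. Define
$$
V'=\Big(\bigoplus_\Omega V_{\Omega,\,J\setminus D(\Omega)}\Big)^{E^J},
$$
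the space of $E^J$-invariants. It contains $M[J]$, and it is a $\Gamma'$-bundle over a set of $E^J$-orbits. An invariant vector on an orbit is determined by its component at one point. So $V'$ has rank at most $c$, and we may take its coordinates to be a subset of the coordinates in the split fibers.

A piece $V_{\Omega,J_1}$ contributes only to the sets $J=J_1\cup J_2$ with $J_2\subseteq D$. For $J_2=D$ it contributes at most its dimension. For each of the other, fewer than $4^j$, sets it contributes at most $1/P$ times its dimension. This proves the bound on the sizes.

Finally we compute the inputs of the new problems. Splitting the fibers costs $O(z^\nu)$ by (\ref{MM}). Let $e_i$ be the averaging operator of $S_i$. On $V_{\Omega,J_1}$, the projection onto support $J_1\cup J_2$ is
$$
\prod_{i\in J_2}(1-e_i)\prod_{i\in D\setminus J_2}e_i .
$$
To apply $e_i$ on an $S_i$-orbit, we compute the component of the result at one point as a sum of linear images of the fibers, and then translate it to the other points. This takes two matrix products per fiber. Each piece needs $O(1)$ operators $e_i$, so by (\ref{MM}) the total cost is again $O(z^\nu)$.
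\end{proof}

\subsection{Few simple factors}

\begin{prop}\label{Third}
If $A=Z$ and $k<3j$, the problem can be solved with $O(\Lambda(z))$ operations.
\end{prop}
\begin{proof}
Each $\bar S_i$ is a section of $\Sym(N)$. In a minimal subgroup of $\Sym(N)$ mapping onto $\bar S_i$, the stabilizer of a moved point has proper image. So $\bar S_i$ has a proper subgroup of index at most $N$. By (S1), its parameters satisfy $q^{ar}\le N$, and since $q>N^\delta$ we get $r\le j$. By (S2), the index $h=[\Gamma:EZ]$ is at most $(\log N)^{O(1)}$.

An irreducible representation of $EZ$ induces to $\Gamma$ with at most $h$ constituents, counted with multiplicity. Since $Z$ acts by scalars, the multiplicities $m_\chi$ of the $E$-module $M$ are therefore at most $\mu h$.

By (S3), $E$ is a quotient of a direct product of $k$ groups $\mathbf G^F$. Let $B\le E$ be the image of the product of their Borel subgroups. The sum in Theorem \ref{Borel} is multiplicative over direct products, and $k$ and the ranks are bounded. Hence
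$$
\dim\End_B(M)=\sum_{\chi,\chi'}m_\chi m_{\chi'}\langle\chi,\chi'\rangle_B\le\mu h\sum_\chi m_\chi\,O(\chi(1))\le\mu b\dim M .
$$

The group $B$ is solvable, so Theorem \ref{Good groups} gives coordinates in a Fourier basis of the $B$-module $V$. For each model $\beta$ of $B$, keep a set of coordinates of $\Hom_B(\beta,V)$ that restricts to a coordinate system on $\Hom_B(\beta,M)$. This gives coordinates in a Fourier basis of the $B$-module $M$. Now choose models of $\Gamma$ adapted to those of $B$, and apply Lemma \ref{Change} to $B$ with $t=\mu b$.
\end{proof}

\section{Efficient computation of the Fourier transform}\label{Computation}

We can now prove the main theorem.

\begin{thm}\label{Main}
For every $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. Let a finite group $G$ act transitively on a set $X$ with $N$ elements, and let $\mu$ be the largest multiplicity of an irreducible representation in $\mathcal F$. Then there is a Fourier transform on $X$ such that it and its inverse can be applied with at most
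$$
C_\epsilon\,\mu^{2-\omega/2}\,N^{\omega/2+\epsilon}
$$
operations.
\end{thm}
\begin{proof}
We may assume that $N$ is large and that $G$ acts faithfully. Start from the problem $(G,1,\mathcal F,\mathcal F,1)$, which has size $N$. Apply Propositions \ref{First} and \ref{Second} repeatedly, until Proposition \ref{Third} applies.

Consider a branch of the recursion. The dimension of $M$ never increases, so at most $\log_2N$ steps halve it. Any other step given by Proposition \ref{First} leaves $\Gamma'/Z'\cong\Gamma/A$. It does not increase $\kappa$, and the next step is given by Proposition \ref{Second} or \ref{Third}. A step given by Proposition \ref{Second} multiplies $\kappa$ by at most $5/6$, and we always have $\kappa\le N/2$. So there are $O(\log N)$ steps between two halvings, and the recursion has depth $O(\log^2N)$.

The sizes of the problems at any given depth add up to at most
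$$
N(1+4^j/P)^{O(\log^2N)}\le2N,
$$
because $P$ is a fixed positive power of $N$. The total cost is therefore
$$
O\big(\log^2N\cdot\Lambda(2N)\big)=O\big(\mu^{2-\omega/2}N^{\omega/2+5\epsilon}\big).
$$

The models are unitary, so $\mathcal F$ has an orthonormal Fourier basis for the same models. We pass to it by Lemma \ref{Orbits} with $t=c=1$. The resulting matrix is unitary, so its inverse is its conjugate transpose. This has the same complexity up to a constant factor, by the transposition principle \cite[Chapter 13]{BCS}. Replacing $\epsilon$ by $\epsilon/5$ finishes the proof.
\end{proof}

\begin{cor}\label{Exponents}
Let $X$ be a homogeneous space of $G$ with $N$ points.

a) If $X$ comes from a Gelfand pair, it has a Fourier transform of cost $O(N^{\omega/2+\epsilon})$.

b) In all cases, $X$ has a Fourier transform of cost $O(N^{1+\omega/4+\epsilon})$.

c) For every $\epsilon$ there is $\delta>0$ such that the bound in a) holds, whatever the multiplicities, if $G$ has no composition factor of Lie type with $q>N^\delta$.
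\end{cor}
\begin{proof}
Part a) is the case $\mu=1$. For b), we have $m_\pi\le d_\pi$ and $m_\pi d_\pi\le N$, so $\mu\le\sqrt N$. For c), use Theorem \ref{Good groups} in place of the recursion.
\end{proof}

Part c) covers all homogeneous spaces of solvable groups, of symmetric groups, and of groups of Lie type over a fixed field. The multiplicities cost more than this only in Proposition \ref{Third}. We do not know whether the factor $\mu^{2-\omega/2}$ can be removed there. A test case is $SL_2(q^5)/SL_2(q)$.

\section{Application to the computation of isotypic components}\label{Applications}

For $f\in\mathcal F$, let $f_\pi$ be the projection of $f$ onto the isotypic component of $\pi\in\Irr(G)$. Let $T(X)$ denote any of the bounds in Theorem \ref{Main} and Corollary \ref{Exponents} that applies to $X$.

\begin{thm}
For any set $\Pi\subseteq\Irr(G)$, the function $\sum_{\pi\in\Pi}f_\pi$ can be computed with $O(T(X))$ operations. All the weights $\|f_\pi\|^2$ can be computed with $O(T(X))$ operations and $N$ evaluations of $|\cdot|^2$.
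\end{thm}
\begin{proof}
Each isotypic component is spanned by a part of the orthonormal Fourier basis. For the projection, transform $f$, set the coordinates outside $\Pi$ to zero, and transform back. For the weights, add the squared moduli of the coordinates in each component.
\end{proof}

\begin{thm}
Every vertex-transitive graph on $N$ vertices has an orthonormal basis of eigenvectors of its adjacency matrix in which any function can be expanded with $O(N^{1+\omega/4+\epsilon})$ operations. If the graph is distance-transitive, $O(N^{\omega/2+\epsilon})$ operations suffice.
\end{thm}
\begin{proof}
Let $G$ be the automorphism group. The adjacency matrix commutes with $G$, so it acts as a Hermitian operator on each space $\Hom_G(\pi,\mathcal F)$. Orthonormal eigenbases of these spaces define an orthonormal Fourier basis made of eigenvectors. We reach it from the basis of Corollary \ref{Exponents} by Lemma \ref{Orbits} with $t=c=1$. If the graph is distance-transitive, the matrices commuting with $G$ are spanned by the distance matrices. These are symmetric, so they commute with each other, and $\mathcal F$ is multiplicity-free.
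\end{proof}

\end{document}
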